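\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Saturation of Kronecker coefficients]{Saturation of Kronecker coefficients\\ up to a polynomial shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda,\mu,\nu$ be partitions with at most $m$ rows, where $m\ge4$, and suppose that the Kronecker coefficient $g(N\lambda,N\mu,N\nu)$ is positive for some $N$. We prove that $g(\lambda+M\rho,\mu+M\rho,\nu+M\rho)$ is positive for every $M\ge 400m^4$, where $\rho=(m,\dots,2,1)$. A positive coefficient can also be reached by deleting at most $3m^2$ cells from each partition. Moreover, up to a shift by $O(m^4)$ cells, all Kronecker coefficients count lattice points in slices of a convex cone. We deduce uniform asymptotics, a shifted log-concavity, and a randomized polynomial time test for positivity with additive error.
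\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Kronecker coefficients are the structure constants in the expansion
$$s_\mu\ast s_\nu=\sum_\lambda g(\lambda,\mu,\nu)\,s_\lambda$$
of the internal product of two Schur functions. Two long-standing problems are to find something that they count and to say which of them are non-zero. For the external product both problems have one answer. A Littlewood--Richardson coefficient counts the lattice points of a polytope, and by the saturation theorem of Knutson and Tao \cite{KT} it is non-zero as soon as some multiple of its three partitions has a non-zero coefficient. Its positivity is therefore decided by linear inequalities.

For the internal product, positive rules are known for special shapes, including one hook \cite{Bla}, one two-row shape \cite{PPS,Forests}, and a polyhedral rule for two two-row shapes \cite{FX}. The triples with a positive multiple are the lattice points of the \emph{Kronecker cone} \cite{Kly,CHM}, whose inequalities have been studied extensively \cite{VW,BCMW,BDR}. However, saturation fails. We call a lattice point of the cone whose coefficient is zero a \emph{hole}.

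Our starting point was the paper of Brown, van Willigenburg and Zabrocki \cite{BvWZ}, which expands $s_{(d,d)}\ast s_{(d+k,d-k)}$ as a sum over explicit sets of partitions, so that the holes can be seen. The first two cases, the former from \cite{GWXZ}, are
\begin{equation}\label{eq:catalan}
s_{(d,d)}\ast s_{(d,d)}=\sum_{\lambda\in P}s_\lambda,\qquad
s_{(d,d)}\ast s_{(d+1,d-1)}=\sum_{\lambda\notin P}s_\lambda .
\end{equation}
Here $\lambda\vdash 2d$ has four parts, some possibly zero, and $P$ consists of those $\lambda$ whose parts all have the same parity. Thus there are infinitely many holes even with two, two and four rows. In general the holes are much less orderly. They refute Mulmuley's strong saturation conjecture \cite{BOR} and the saturation conjecture for reduced Kronecker coefficients \cite{PP}, and deciding whether a Kronecker coefficient is positive is NP-hard \cite{IMW}.

We show that all holes lie in a thin layer along the boundary of the cone. Consider triples $p=(\lambda,\mu,\nu)$ with at most $m$ rows each. Our main result, Theorem~\ref{thm:sat}, constructs a single triple $\sigma$ of partitions of size at most $42m^4$ such that
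\begin{equation}\label{eq:intro-sat}
g(Np)>0\ \text{ for some }N\ge1\quad\Longrightarrow\quad g(p+\sigma)>0 .
\end{equation}
There is no hypothesis on the shapes, and $\sigma$ does not depend on their size. For $m\ge4$ we may use a multiple of the staircase $\rho=(m,\dots,2,1)$ instead (Corollary~\ref{cor:stair}). The same hypothesis then gives
$$g(\lambda+M\rho,\ \mu+M\rho,\ \nu+M\rho)>0\qquad\text{for all }M\ge 400m^4 .$$
We may also move in the opposite direction. By Corollary~\ref{cor:delete}, every hole becomes a triple with positive coefficient after at most $3m^2$ suitably chosen cells are deleted from each partition. The exponent $2$ cannot be lowered below $3/2$.

The reason for \eqref{eq:intro-sat} is a statement about the values of the coefficients. Theorem~\ref{thm:lattice} gives a convex cone $\cC$ of non-negative three-dimensional arrays, and a triple $\sigma_0$ of size at most $6m^4$, such that
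\begin{equation}\label{eq:intro-count}
\kappa(p-\sigma_0)\ \le\ g(p)\ \le\ \kappa(p)
\end{equation}
for every $p$, where $\kappa(p)$ is the number of integer arrays in $\cC$ with margins $p$. This falls short of a combinatorial rule, since it is not an equality and we do not have inequalities for $\cC$. It is nevertheless enough to give several of the consequences that a polyhedral rule would have.

The closest earlier results are as follows. The triples with positive coefficient form a finitely generated semigroup \cite{CHM}. It follows formally that for each $m$ there is \emph{some} $\sigma$ as in \eqref{eq:intro-sat} for all $p$ in the group that they generate. The known degree bounds for generators \cite{Der} are exponential in $m$, and we know of no earlier polynomial bound on $\sigma$. Quantum spectrum estimation finds a positive triple near any point of size $n$ in the cone \cite{CHM,BCI}, but at a distance of order $\sqrt{n\log n}$ for fixed $m$. Leading terms and convex bodies were brought to multiplicity problems by Okounkov \cite{Ok1}, and the general theory \cite{KK} gives asymptotic statements without a uniform error. Narayanan \cite{Nar} compared Littlewood--Richardson coefficients with volumes on a shifted cone, using hives.

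Our method is to take roots of highest weight vectors. This is rarely possible over $\Q$. Modulo a large prime $\ell$, however, we can extract an $\ell$-th power from a polynomial, and the cost of doing so turns out not to depend on $\ell$. The idea that one fixed multiplier controls all $\ell$-th roots comes from the test elements of Hochster and Huneke \cite{HH} and the Jacobian theorem of Lipman and Sathaye \cite{LS}; see also \cite{ELS} for uniform approximation by multiplier ideals. We use none of this theory, and the proofs of \eqref{eq:intro-sat} and \eqref{eq:intro-count} are elementary.

Section~\ref{sec:background} fixes notation and gives a normal form for three-dimensional arrays. Section~\ref{sec:lattice} proves \eqref{eq:intro-count}, and Section~\ref{sec:sat} derives \eqref{eq:intro-sat} from it. Section~\ref{sec:delete} proves the theorem on deleting cells, which holds for plethysm coefficients as well. Section~\ref{sec:consequences} contains the enumerative and algorithmic consequences.

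\section{Background}\label{sec:background}

\subsection{Partitions and the Kronecker cone}
We fix integers
$$2\le a\le b\le c\le ab,$$
called the \emph{format}. The results in the introduction are the case $a=b=c=m$.

A \emph{triple} is a point $p=(\lambda,\mu,\nu)\in\R^a\times\R^b\times\R^c$ whose three components have the same sum $|p|$, its \emph{size}. Let $\Lambda$ be the lattice of integer triples. We pad partitions with zeros and add them as vectors. For $p\in\Lambda$ we write $g(p)$ for the Kronecker coefficient, with $g(p)=0$ unless all three components are partitions. A \emph{position} is an element $\omega=(i,j,k)$ of $[a]\times[b]\times[c]$, and $\eps_\omega$ is the triple of unit vectors $(e_i,e_j,e_k)$.

The \emph{Kronecker cone} $\cK$ is the set of non-negative real combinations of the triples with $g(p)>0$. These triples form a semigroup, so $p\in\Lambda$ lies in $\cK$ if and only if $g(Np)>0$ for some $N\ge1$. By \cite{Kly,CHM} the cone $\cK$ is closed and has the following description. Given $x\in\C^a\otimes\C^b\otimes\C^c$, flatten it to a matrix $X$ with $a$, $b$ or $c$ rows, and list the eigenvalues of $XX^*$ in decreasing order. Then $\cK$ is the set of triples obtained in this way. We need only one case of this.

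\begin{lemma}\label{lem:free}
Let $\Phi$ be a set of positions, any two of which differ in at least two coordinates, and let $r_\omega\ge0$. If the components of $p=\sum_{\omega\in\Phi}r_\omega\eps_\omega$ are weakly decreasing, then $p\in\cK$.
\end{lemma}

\begin{proof}
Take $x_\omega=\sqrt{r_\omega}$ on $\Phi$ and $x_\omega=0$ elsewhere. The three matrices $XX^*$ are diagonal, and their diagonals are the components of $p$.
\end{proof}

The \emph{depth} of $p\in\cK$ is the largest $t$ such that $p-t\eps_\omega\in\cK$ for every position $\omega$. In words, we can remove $t$ cells from any one row of each partition without leaving the cone. By convexity,
\begin{equation}\label{eq:depth}
p-\sum_\omega r_\omega\eps_\omega\in\cK\qquad\text{whenever } r_\omega\ge0\text{ and }\sum_\omega r_\omega\le\operatorname{depth}(p).
\end{equation}

\subsection{Highest weight vectors}
Let $x=(x_{ijk})$ be an $a\times b\times c$ array of variables. An element $h=(h_A,h_B,h_C)$ of $GL_a\times GL_b\times GL_c$ acts on arrays by
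$$(x\cdot h)_{ijk}=\sum_{i',j',k'}x_{i'j'k'}\,(h_A)_{i'i}\,(h_B)_{j'j}\,(h_C)_{k'k}.$$
Let $U$ be the subgroup in which all three matrices are upper unitriangular. Let $R\subseteq\Q[x]$ be the ring of polynomials with $F(x\cdot h)=F(x)$ for all $h\in U$. Equivalently, $R$ is the common kernel of the \emph{raising operators}, which are the derivations $\sum_{j,k}x_{ijk}\,\partial/\partial x_{i+1,j,k}$ and their analogues in the other two indices.

Give $x_\omega$ the weight $\eps_\omega$, and let $R_p$ be the part of $R$ of weight $p$. By Schur--Weyl duality, $g(p)$ is the multiplicity of the irreducible representation of highest weight $p$ in $\Q[x]$. Hence
\begin{equation}\label{eq:hwv}
g(p)=\dim R_p .
\end{equation}

\subsection{A normal form}
From $x$ we form three matrices:
\begin{itemize}
\item $M_A=(x_{ij1})$, with rows $i$ and columns $j$;
\item $M_B=(x_{1jk})$, with rows $j$ and columns $k$;
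\item $M_C=(x_{ijk})$, with rows $k$ and columns $(i,j)$ in lexicographic order.
\end{itemize}
Each has at least as many columns as rows. Let $Q_r$ and $P_r$ be the leading principal $r\times r$ minors of $M_A$ and $M_C$, with $Q_0=P_0=1$. The leading principal minors of $M_B$ are then $P_1,\dots,P_b$.

Let $\Omega$ be the set of positions that lie below the diagonal in none of the three matrices. That is, we discard the three disjoint sets
$$\{(i,j,1):i>j\},\qquad\{(1,j,k):j>k\},\qquad\{(i,j,k):k>(i-1)b+j\}.$$
Let $S$ be the space of arrays supported on $\Omega$, and let $E_\omega$ be the array with a single $1$ in position $\omega$. The diagonal entries of all three matrices have their positions in $\Omega$, so each $P_r$ and $Q_r$ restricts on $S$ to a monomial with coefficient $1$. For $\omega=(i,j,k)\in\Omega$ put
$$B_\omega=Q_{i-1}P_{j-1}P_{k-1},\qquad D_\omega=B_\omega\, Q_iP_jP_k,\qquad D=\prod_{\omega\in\Omega}D_\omega .$$

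\begin{lemma}\label{lem:normal}
There is a unique $h\in U$ with entries in $\Q(x)$ such that $y=x\cdot h$ is supported on $\Omega$. It has the following properties.
\begin{enumerate}
\item For $\omega\in\Omega$, the function $y_\omega$ is $U$-invariant, is homogeneous of degree $1$, and restricts to $x_\omega$ on $S$.
\item Every $F\in R$ is a polynomial in the $y_\omega$, namely $F=F|_S(y)$. The minors $P_r$ and $Q_r$ lie in $R$ and are monomials in the $y_\omega$.
\item The function $B_\omega y_\omega$ lies in $\Z[x]$. If $u_\omega$ denotes the array $y_\omega E_\omega\cdot h^{-1}$, then the entries of $D_\omega u_\omega$ lie in $\Z[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $x$ by $x\cdot h$ with $h\in U$ changes the three matrices to
$$h_A^TM_Ah_B,\qquad h_B^TM_Bh_C,\qquad h_C^TM_C(h_A\otimes h_B).$$
The left factors are lower unitriangular and the right factors are upper unitriangular, so $P_r$ and $Q_r$ are invariant. Moreover, $x\cdot h$ is supported on $\Omega$ if and only if each of $h_A^TM_A$, $h_B^TM_B$, $h_C^TM_C$ vanishes below the diagonal.

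Let $M$ be one of the three matrices, with leading principal minors $\Delta_r$. Gaussian elimination gives a unique factorization $M=LT$ in which $L$ is lower unitriangular and $T$ vanishes below the diagonal. So $h$ exists and is unique, its component being $(L^{-1})^T$. Uniqueness gives (1). The identity $F(x)=F(x\cdot h)$ gives (2).

By Cramer's rule, the entries in row $r$ of $L^{-1}$ are minors of $M$, up to sign, divided by $\Delta_{r-1}$. For $s\ge r$, the entry $L_{sr}$ is the minor of $M$ on rows $1,\dots,r-1,s$ and columns $1,\dots,r$, divided by $\Delta_r$. Now $y_{ijk}$ uses only columns $i,j,k$ of $h_A,h_B,h_C$ respectively, and $E_{ijk}\cdot h^{-1}$ is the tensor product of rows $i,j,k$ of their inverses. This proves (3).
\end{proof}

For $\gamma\in\R^\Omega$ we write $|\gamma|=\sum\gamma_\omega$, and we call $\pi(\gamma)=\sum\gamma_\omega\eps_\omega$ the \emph{margins} of $\gamma$. Define $\beta_\omega,\delta\in\N^\Omega$ by $B_\omega=y^{\beta_\omega}$ and $D=y^\delta$. Comparing degrees,
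\begin{equation}\label{eq:degrees}
|\beta_{ijk}|=i+j+k-3,\qquad |\delta|=\sum_{(i,j,k)\in\Omega}\bigl(2(i+j+k)-3\bigr)\le 6abc^2 .
\end{equation}

\section{Kronecker coefficients and lattice points}\label{sec:lattice}

Fix a lexicographic order on $\N^\Omega$. The \emph{leading exponent} of a non-zero $F=\sum_\eta F_\eta y^\eta$ in $R$ is the largest $\eta$ with $F_\eta\ne0$. Let $\Gamma\subseteq\N^\Omega$ be the semigroup of all leading exponents. A space of polynomials has as many leading exponents as its dimension, so \eqref{eq:hwv} gives
\begin{equation}\label{eq:gamma}
g(p)=\#\{\gamma\in\Gamma:\pi(\gamma)=p\}.
\end{equation}
Let $\cC\subseteq\R^\Omega$ be the convex cone of finite non-negative combinations of elements of $\Gamma$. Then $\pi(\cC)=\cK$. We write $\cC_p=\cC\cap\pi^{-1}(p)$, which is a bounded convex set, and $\kappa(p)=\#(\cC_p\cap\Z^\Omega)$.

\begin{theorem}\label{thm:lattice}
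If $\gamma\in\cC\cap\Z^\Omega$, then $\gamma+\delta\in\Gamma$.
\end{theorem}

Together with \eqref{eq:degrees} and \eqref{eq:gamma} this gives at once the following.

\begin{corollary}\label{cor:count}
The triple $\sigma_0=\pi(\delta)$ has size at most $6abc^2$, and for every $p\in\Lambda$,
$$\kappa(p-\sigma_0)\le g(p)\le\kappa(p).$$
\end{corollary}

\begin{remark}
We do not know whether $\Gamma$ is finitely generated. Thus even the existence of an array $\delta$ as in Theorem~\ref{thm:lattice}, with no bound on its size, is not a formal fact about semigroups.
\end{remark}

The proof rests on the next lemma. The functions $y_\omega$ lie in $\Z[x][1/D]$, and $D$ is non-zero modulo every prime $\ell$, so they can be reduced to elements of $\F_\ell(x)$.

\begin{lemma}\label{lem:project}
Let $F=\sum_\eta F_\eta y^\eta$ lie in $R\cap\Z[x]$, let $\ell$ be a prime, and let $\zeta\in\Z^\Omega$. Then in $\F_\ell(x)$ the function
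$$D^{\ell-1}\sum_{\eta\equiv\zeta\ (\mathrm{mod}\ \ell)}F_\eta\, y^\eta$$
is a polynomial in $x$.
\end{lemma}

\begin{proof}
The $F_\eta$ are integers, since they are the coefficients of $F|_S$. We have $x=y\cdot h^{-1}=\sum_\omega u_\omega$. Introduce variables $s_\omega$ for $\omega\in\Omega$. Since $F$ is $U$-invariant,
$$F\Bigl(x+\sum_\omega s_\omega u_\omega\Bigr)
=F\Bigl(\sum_\omega(1+s_\omega)y_\omega E_\omega\Bigr)
=\sum_\eta F_\eta\,y^\eta\prod_\omega(1+s_\omega)^{\eta_\omega}.$$
By Lemma~\ref{lem:normal}(3), the left side is a polynomial in the quantities $s_\omega/D_\omega$ with coefficients in $\Z[x]$. Taking the coefficient of $s^\alpha$ we find that
\begin{equation}\label{eq:binom}
\prod_\omega D_\omega^{\alpha_\omega}\cdot\sum_\eta F_\eta\,y^\eta\prod_\omega\binom{\eta_\omega}{\alpha_\omega}\ \in\ \Z[x]
\qquad\text{for all }\alpha\in\N^\Omega.
\end{equation}
Now consider $\chi(\eta)=\prod_\omega\bigl(1-(\eta_\omega-\zeta_\omega)^{\ell-1}\bigr)$. This is an integer polynomial of degree $\ell-1$ in each $\eta_\omega$. It is therefore an integer combination of the products of binomial coefficients in \eqref{eq:binom} with all $\alpha_\omega\le\ell-1$. Hence
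$$D^{\ell-1}\sum_\eta\chi(\eta)F_\eta\,y^\eta\in\Z[x].$$
By Fermat's little theorem, $\chi(\eta)$ is congruent to $1$ modulo $\ell$ if $\eta\equiv\zeta$, and to $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Since $D\in R$, we may assume that $\gamma\ne0$. By Carath\'eodory's theorem $\gamma$ is a non-negative combination of linearly independent elements of $\Gamma$, and the coefficients are then rational. So $N\gamma\in\Gamma$ for some $N\ge1$. Choose a homogeneous $f\in R\cap\Z[x]$ with leading exponent $N\gamma$, and put $t=N|\gamma|$. Let $\ell$ be any prime that exceeds $t|\delta|$ and does not divide the leading coefficient of $f$.

We first construct the required highest weight vector modulo $\ell$. Write $\ell=jN+r$ with $0\le r<N$, and set
$$F=f^{\,j}\,D^t\,y^{r\gamma}.$$
Each $Dy_\omega$ lies in $\Z[x]$ and $r|\gamma|\le t$, so $F\in R\cap\Z[x]$. It is homogeneous, its leading exponent is $\ell\gamma+t\delta$, and its leading coefficient is not divisible by $\ell$.

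The entries of $t\delta$ are less than $\ell$. Hence the exponents in $\N^\Omega$ congruent to $t\delta$ are exactly the $\ell\theta+t\delta$ with $\theta\in\N^\Omega$. Define
$$G=\sum_{\theta\in\N^\Omega}F_{\ell\theta+t\delta}\;y^\theta\ \in\ \F_\ell[y].$$
This is homogeneous with leading exponent $\gamma$. In characteristic $\ell$ we have
$$\sum_{\eta\equiv t\delta}F_\eta\,y^\eta=D^t\,G^\ell .$$
By Lemma~\ref{lem:project}, the function $D^{t-1}(DG)^\ell$ lies in $\F_\ell[x]$. If an irreducible polynomial occurred in the reduced denominator of $DG$, its $\ell$-th power would divide $D^{t-1}$. This is impossible because $\deg D^{t-1}<\ell$. Therefore $H=DG$ lies in $\F_\ell[x]$.

The raising operators annihilate each $y_\omega$ in $\Z[x][1/D]$, and so also modulo $\ell$. Furthermore, $H|_S$ is obtained from $y^\delta G$ by replacing each $y_\omega$ with $x_\omega$. Thus $H$ has the following properties.
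\begin{enumerate}
\item It is homogeneous of degree $|\gamma+\delta|$ and is annihilated by the raising operators.
\item The coefficient of $x^{\gamma+\delta}$ is non-zero. After rescaling we may take it to be $1$.
\item The coefficient of $x^\eta$ is zero for all $\eta\in\N^\Omega$ with $\eta>\gamma+\delta$.
\end{enumerate}

It remains to return to characteristic zero. Conditions (1)--(3) form a finite system of linear equations in the coefficients of $H$. This system has integer coefficients and does not depend on $\ell$. If it had no rational solution, then an integer combination of its equations would read $0=n_0$ with $n_0\ne0$, and it would be solvable modulo only finitely many primes. We have solved it modulo all large primes, so it has a rational solution. That solution is an element of $R$ with leading exponent $\gamma+\delta$.
\end{proof}

\section{The Kronecker coefficient $g(p+\sigma)$}\label{sec:sat}

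A non-empty slice $\cC_p$ need not contain a lattice point, so Theorem~\ref{thm:lattice} does not yet give saturation. We supply the missing lattice point by a second shift.

The positions $(i,2,2)$, $(a,j,2)$ and $(a,b,k)$ lie in $\Omega$ for all $i,j,k$. For a triple $p=(\lambda,\mu,\nu)$ put
$$\iota(p)=\sum_i\lambda_iE_{i22}+\sum_j\mu_jE_{aj2}+\sum_k\nu_kE_{abk}-|p|\,(E_{a22}+E_{ab2}).$$
Then $\pi(\iota(p))=p$. For $\omega\in\Omega$, the integer array $z_\omega=E_\omega-\iota(\eps_\omega)$ has zero margins, and the absolute values of its entries $z_\omega(\omega')$ sum to at most $6$. Define
$$\tau=\sum_{\omega,\omega'\in\Omega}|z_\omega(\omega')|\,(E_{\omega'}+2\beta_{\omega'}),\qquad\sigma=\pi(\tau+\delta).$$
By \eqref{eq:degrees} we have $|E_{\omega'}+2\beta_{\omega'}|\le6c$, so $|\tau|\le36abc^2$ and
$$|\sigma|\le 42\,abc^2 .$$

Let $L=\Z^\Omega\cap\ker\pi$. This is a lattice of rank
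$$e=abc-\tbinom a2-\tbinom b2-\tbinom c2-(a+b+c-2).$$
Let $v(p)$ be the $e$-dimensional volume of $\cC_p$, normalized so that $L$ has covolume $1$. In particular $v(p)=0$ for $p\notin\cK$.

\begin{theorem}\label{thm:sat}
Let $p\in\Lambda$. If $g(Np)>0$ for some $N\ge1$, then $g(p+\sigma)>0$. Moreover, for every $p\in\Lambda$,
\begin{equation}\label{eq:sandwich}
v(p-\sigma)\le g(p)\le v(p+\sigma).
\end{equation}
\end{theorem}

Since $\sigma$ consists of the margins of a non-negative array, \eqref{eq:depth} turns this into a statement that does not mention $\sigma$.

\begin{corollary}\label{cor:depth}
Every integer triple in $\cK$ of depth at least $42\,abc^2$ has a positive Kronecker coefficient. In particular, if $p\in\cK\cap\Lambda$ has depth $t>0$, then $g(Np)>0$ for every integer $N\ge42\,abc^2/t$.
\end{corollary}

\begin{remark}
One cannot always take a shift consisting of full columns. In the format $(2,2,4)$, equation \eqref{eq:catalan} shows that $((d,d),(d,d),\lambda)$ is a hole when $\lambda\notin P$. It remains a hole after any multiple of $((2,2),(2,2),(1,1,1,1))$ is added.
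\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Let $Z=\{\sum_\omega t_\omega z_\omega:|t_\omega|\le1\}$. We claim that
\begin{equation}\label{eq:absorb}
\tau+Z\subseteq\cC .
\end{equation}
Indeed, $B_\omega$ and $B_\omega y_\omega$ lie in $R$ by Lemma~\ref{lem:normal}, so $\beta_\omega$ and $E_\omega+\beta_\omega$ lie in $\Gamma$. For $|t|\le1$ it follows that
$$(E_\omega+2\beta_\omega)+tE_\omega=(1+t)(E_\omega+\beta_\omega)+(1-t)\beta_\omega\in\cC .$$
Every element of $\tau+Z$ is a sum of such arrays, which proves \eqref{eq:absorb}.

Any real array $\gamma$ with margins $p$ satisfies
\begin{equation}\label{eq:expand}
\gamma=\iota(p)+\sum_\omega\gamma_\omega z_\omega .
\end{equation}
Suppose that $g(Np)>0$, and choose $\gamma\in\cC_p$. Then $\gamma'=\iota(p)+\sum_\omega\lfloor\gamma_\omega\rfloor z_\omega$ is an integer array with margins $p$, and $\gamma'-\gamma\in Z$. By \eqref{eq:absorb} we have $\gamma'+\tau\in\cC$. Theorem~\ref{thm:lattice} gives $\gamma'+\tau+\delta\in\Gamma$, and hence $g(p+\sigma)>0$.

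We turn to \eqref{eq:sandwich}. By \eqref{eq:expand} the translates of $Z$ by $L$ cover $\ker\pi$. So $Z$ contains a measurable fundamental domain $Z_0$ for $L$, which has volume $1$. Let $p\in\Lambda$.

As $\gamma$ runs over the lattice points of $\cC_p$, the sets $\gamma+\tau+\delta+Z_0$ are disjoint, and by \eqref{eq:absorb} they lie in $\cC_{p+\sigma}$. Therefore $g(p)\le\kappa(p)\le v(p+\sigma)$.

In the other direction, every point of $\cC_p+\tau$ lies in $\gamma+Z_0$ for some integer array $\gamma$ with margins $p+\pi(\tau)$. This $\gamma$ belongs to $\cC_p+\tau-Z_0\subseteq\cC$. Therefore
$$v(p)\le\kappa(p+\pi(\tau))\le g(p+\sigma)$$
by Corollary~\ref{cor:count}. Replacing $p$ by $p-\sigma$ completes the proof.
\end{proof}

\subsection{Shifting by a staircase}
In this subsection $a=b=c=m\ge4$, and we write $\rho=(m,\dots,2,1)$ and $\brho=(\rho,\rho,\rho)$. A \emph{root} is a triple with one component $e_k-e_l$, where $k\ne l$, and the other two components zero. It is \emph{simple} if $l=k+1$.

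\begin{corollary}\label{cor:stair}
Let $\lambda,\mu,\nu$ be partitions of the same size with at most $m$ rows. If $g(N\lambda,N\mu,N\nu)>0$ for some $N\ge1$, then
$$g(\lambda+M\rho,\ \mu+M\rho,\ \nu+M\rho)>0\qquad\text{for all integers }M\ge378m^4 .$$
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:free}, the cone $\cK$ contains $\brho+\eps_{ijk}$ whenever $i,j,k$ are distinct. It also contains $\brho-(d,d,d)$ for every vector $d$ of zeros and ones. Given $k\ne l$, choose $i,j$ so that $i,j,k,l$ are distinct, and put $d=e_i+e_j+e_l$. Then
$$\eps_{ijk}+\eps_{jli}+\eps_{lij}-(d,d,d)=(0,0,e_k-e_l).$$
By symmetry it follows that
\begin{equation}\label{eq:root}
4\brho+\alpha\in\cK\qquad\text{for every root }\alpha .
\end{equation}
For any position $(i,j,k)$, the triple $-\eps_{ijk}$ is the sum of $-\eps_{iii}$ and at most two roots, so $9\brho-\eps_{ijk}\in\cK$. Hence $p+M\brho$ has depth at least $M/9$ for every $p\in\cK$, and Corollary~\ref{cor:depth} applies.
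\end{proof}

The \emph{reduced Kronecker coefficient} $\bar g(\alpha,\beta,\gamma)$ is the limit of the sequence
$$g\bigl((n-|\alpha|,\alpha),(n-|\beta|,\beta),(n-|\gamma|,\gamma)\bigr),$$
which is weakly increasing in $n$ \cite{Bri}. Kirillov and Klyachko conjectured that these coefficients are saturated, and Pak and Panova \cite{PP} disproved this. The conjecture holds after a shift.

\begin{corollary}
Let $\alpha,\beta,\gamma$ have at most $m-1$ rows, and let $\rho'=(m-1,\dots,1)$. If $\bar g(N\alpha,N\beta,N\gamma)>0$ for some $N\ge1$, then $\bar g(\alpha+M\rho',\beta+M\rho',\gamma+M\rho')>0$ for all integers $M\ge378m^4$.
\end{corollary}

\begin{proof}
Add sufficiently long first rows, apply Corollary~\ref{cor:stair}, and remove the first rows again.
\end{proof}

\section{Deleting cells}\label{sec:delete}

If the correction is allowed to depend on the triple, then it can be made much smaller. The argument needs no normal form, so we give it in greater generality. Let
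$$G=GL_{m_1}\times\dots\times GL_{m_k},\qquad w=\dim G=m_1^2+\dots+m_k^2 .$$
The irreducible polynomial representations $V_p$ of $G$ over $\C$ are indexed by $k$-tuples $p$ of partitions. We write $p'\subseteq p$ if each diagram of $p'$ is contained in the corresponding diagram of $p$.

\begin{theorem}\label{thm:delete}
Let $W$ be a non-trivial irreducible polynomial representation of $G$, let $p$ be a $k$-tuple of partitions, and let $n\ge w$ be an integer. If $V_{Np}$ occurs in $\Sym^{Nn}W$ for some $N\ge1$, then $V_{p'}$ occurs in $\Sym^{n-w}W$ for some $p'\subseteq p$.
\end{theorem}

The choice $W=\C^m\otimes\C^m\otimes\C^m$ gives the following corollary. When $n<3m^2$ we simply delete every cell.

\begin{corollary}\label{cor:delete}
Let $\lambda,\mu,\nu\vdash n$ have at most $m$ rows, and suppose that $g(N\lambda,N\mu,N\nu)>0$ for some $N\ge1$. Then one can delete at most $3m^2$ cells from each of $\lambda,\mu,\nu$ so that the resulting partitions have a positive Kronecker coefficient.
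\end{corollary}

\begin{remark}
The bound $3m^2$ cannot be replaced by $o(m^{3/2})$. Take $m=2r^2$ and $\lambda=\mu=\nu=(r^m)$. This triple has size $2r^3$ and lies in $\cK$ by Lemma~\ref{lem:free}. If $g(\alpha,\beta,\gamma)>0$, then the length of $\alpha$ is at most the product of the lengths of $\beta$ and $\gamma$. Conjugating $\beta$ and $\gamma$ shows that it is also at most $\beta_1\gamma_1$. So a positive triple inside $(\lambda,\mu,\nu)$ has size at most $r^3$, and at least $r^3=(m/2)^{3/2}$ cells must be deleted.
\end{remark}

\begin{remark}
A tensor product of $k$ standard representations gives the corresponding statement for multiple Kronecker products. The choice $W=S_\nu(\C^{m_1})\otimes\C^{m_2}$ gives it for the plethysm coefficients $\langle s_\mu[s_\nu],s_\lambda\rangle$.
\end{remark}

We use two standard facts about $G$ over an algebraically closed field $\F$ of characteristic $\ell$. Write $L(p)$ for the simple module of highest weight $p$. For $q=\ell^r$, write $M^{(r)}$ for the $r$-th Frobenius twist of a module $M$.
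\begin{enumerate}
\item[(A)] If every partition in $p$ has size less than $\ell$, then $L(p)$ has the same character as $V_p$ \cite{Gre}.
\item[(B)] If consecutive parts of the partitions in $\eta$ differ by less than $q$, then $L(\eta+q\theta)\cong L(\eta)\otimes L(\theta)^{(r)}$ for every dominant $\theta$. This is Steinberg's tensor product theorem \cite[II.3.16--17]{Jan}.
\end{enumerate}
The pigeonhole step below is borrowed from the tight closure proof of the Brian\c con--Skoda theorem \cite{HH}.

\begin{proof}[Proof of Theorem~\ref{thm:delete}]
Choose a $G$-stable integral form of $W$, and a primitive integral highest weight vector $f$ of weight $Np$ and degree $Nn$. Choose a prime $\ell$ larger than $N$ and than the size of every partition in $p$. Reduce $f$ to a non-zero highest weight vector in $\Sym W_\F$, where $\F=\overline{\F}_\ell$.

Take a point of $W_\F^*$ at which $f$ does not vanish, and let $A$ be the coordinate ring of the closure of its $G$-orbit. The orbit is stable under scalars, so $A$ is a graded quotient of $\Sym W_\F$. It is a domain of dimension at most $w$ in which $f\ne0$. By Noether normalization there are $t_1,\dots,t_w\in A_1$, some possibly zero, such that $A$ is generated as an $\F[t_1,\dots,t_w]$-module in degrees at most some $n_0$.

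Choose $q=\ell^r$ with $q\equiv1\pmod N$ and $q>n+n_0$, and put $s=n-w$. The space $A_{(q-1)n}$ is spanned by multiples of monomials $t^\alpha$ with $|\alpha|\ge(q-1)n-n_0$. For such $\alpha$,
$$q\sum_i\lfloor\alpha_i/q\rfloor\ \ge\ |\alpha|-(q-1)w\ \ge\ (q-1)s-n_0\ >\ q(s-1).$$
So $t^\alpha$ is divisible by the $q$-th power of a monomial of degree $s$. The $q$-th powers of the elements of $A_s$ form a submodule of $A$ isomorphic to $A_s^{(r)}$. Multiplication therefore gives a surjection of $G$-modules
$$A_s^{(r)}\otimes A_{qw-n}\longrightarrow A_{(q-1)n}.$$

The target contains the non-zero highest weight vector $f^{(q-1)/N}$, so it has $L((q-1)p)$ as a composition factor. Hence $L((q-1)p)$ is a composition factor of $L(p')^{(r)}\otimes L(\eta)$, where $L(p')$ is a composition factor of $A_s$ and $\eta$ is a tuple of partitions.

Dividing the number of columns of each height by $q$, write $\eta=\eta^0+q\eta^1$, where $\eta^0$ and $\eta^1$ are tuples of partitions and $\eta^0$ is as in (B). Then
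$$L(p')^{(r)}\otimes L(\eta)\cong L(\eta^0)\otimes\bigl(L(p')\otimes L(\eta^1)\bigr)^{(r)} .$$
Applying (B) again, we find that
$$(q-1)p=\eta^0+q\theta$$
for some composition factor $L(\theta)$ of $L(p')\otimes L(\eta^1)$. In particular $\theta\subseteq p$, so all the partitions in $\theta$, $p'$ and $\eta^1$ have size less than $\ell$. By (A), $V_\theta$ occurs in $V_{p'}\otimes V_{\eta^1}$, and the Littlewood--Richardson rule gives $p'\subseteq\theta\subseteq p$.

Finally, $L(p')$ is a composition factor of $\Sym^sW_\F$. This module has the same character as $\Sym^sW$, and (A) applies to all of its composition factors. So $V_{p'}$ occurs in $\Sym^sW$.
\end{proof}

\section{Enumerative and algorithmic consequences}\label{sec:consequences}

\subsection{Uniform asymptotics and log-concavity}
The function $v$ is homogeneous of degree $e$. It is log-concave by the Brunn--Minkowski inequality, and $v(p+p')\ge v(p)$ for all $p'\in\cK$. With these properties, \eqref{eq:sandwich} determines Kronecker coefficients up to a small relative error as soon as the depth is polynomially large.

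\begin{corollary}\label{cor:asymptotic}
Let $p\in\cK\cap\Lambda$ have depth $t\ge|\sigma|$. Then
$$\Bigl(1-\frac{|\sigma|}t\Bigr)^e v(p)\ \le\ g(p)\ \le\ \Bigl(1+\frac{|\sigma|}t\Bigr)^e v(p).$$
In particular, if $a=b=c=m$ and $t\ge42m^7$, then $g(p)=\bigl(1+O(m^7/t)\bigr)v(p)$ with an absolute implied constant.
\end{corollary}

\begin{proof}
Put $u=|\sigma|/t$. By \eqref{eq:depth} we have $up-\sigma\in\cK$. Hence $v(p-\sigma)\ge v((1-u)p)$ and $v(p+\sigma)\le v((1+u)p)$. Now apply \eqref{eq:sandwich}, and for the last statement use $e\le m^3$.
\end{proof}

Thus $v(p)=\lim_N N^{-e}g(Np)$ for integer triples of positive depth. So $v$ is the usual leading coefficient of the stretched Kronecker coefficient, which can be computed from the distribution of the marginal spectra of a random tensor \cite{CDKW} without knowing $\cC$.

Okounkov conjectured that Littlewood--Richardson coefficients are log-concave in their three partitions \cite{Ok2}. This is false \cite{CDW}, and since they are special Kronecker coefficients, it is false for the latter too. Again a polynomial shift repairs it.

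\begin{corollary}
If $p$, $p'$ and $(p+p')/2$ are integer triples, then
$$g\Bigl(\frac{p+p'}2+2\sigma\Bigr)^2\ \ge\ g(p)\,g(p').$$
\end{corollary}

\begin{proof}
By \eqref{eq:sandwich} and the log-concavity of $v$, the left side is at least
$$v\Bigl(\frac{p+p'}2+\sigma\Bigr)^2\ge v(p+\sigma)\,v(p'+\sigma)\ge g(p)\,g(p').\qedhere$$
\end{proof}

\subsection{The number of holes and a test for positivity}
From now on $a=b=c=m\ge4$. Let $Y$ be the set of combinations of the $3m-3$ simple roots with coefficients in $[-1,1]$, and let $\xi=12m\brho$. By \eqref{eq:root},
\begin{equation}\label{eq:ball}
\xi+Y\subseteq\cK .
\end{equation}

After the counterexamples of \cite{BOR}, Mulmuley proposed in an appendix to that paper that a form of saturation should still hold for almost all triples. The next corollary is a quantitative statement in that direction.

\begin{corollary}
Among the integer triples of size $n$ in $\cK$, the proportion of holes is at most $138\,m^5/n$.
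\end{corollary}

\begin{proof}
We may assume that $n>138m^5$. Let $K(n)$ be the number of integer triples of size $n$ in $\cK$. The simple roots are a basis for the lattice of integer triples of size zero. With respect to this lattice, the slice of $\cK$ of size $n$ has volume $v_0n^{3m-3}$ for some $v_0>0$. The set $Y$ contains a fundamental domain, so \eqref{eq:ball} and the argument used for \eqref{eq:sandwich} give
$$v_0\,(n'-|\xi|)^{3m-3}\le K(n')\le v_0\,(n'+|\xi|)^{3m-3}\qquad\text{for }n'\ge|\xi| .$$
By Theorem~\ref{thm:sat}, at least $K(n-|\sigma|)$ triples of size $n$ have a positive coefficient. Their proportion is therefore at least
$$\Bigl(\frac{n-|\sigma|-|\xi|}{n+|\xi|}\Bigr)^{3m-3}\ \ge\ 1-\frac{3m\,(|\sigma|+2|\xi|)}n .$$
Finally, $|\sigma|+2|\xi|\le42m^4+12m^2(m+1)\le46m^4$.
\end{proof}

Although positivity is NP-hard even when the partitions are written in unary \cite{IMW}, the difficulty disappears if we allow an additive error that is independent of their size.

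\begin{corollary}
There is a randomized algorithm that takes partitions $\lambda,\mu,\nu\vdash n$ with at most $m$ rows, runs in time polynomial in $n$ and $m$, and with probability at least $2/3$
\begin{enumerate}
\item accepts if $g(\lambda,\mu,\nu)>0$;
\item rejects if $g(\lambda+M\rho,\mu+M\rho,\nu+M\rho)=0$, where $M=400m^4$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Delta$ be the slice of $\cK$ of size $1$. The tensor scaling algorithm of \cite{BFGOWW} solves weak membership in $\Delta$. That is, with bounded error it accepts the rational points of $\Delta$ and rejects those at $\ell^1$-distance more than $\epsilon$ from $\Delta$, in time polynomial in $m$, $1/\epsilon$ and the length of the input. We run it on $p/n$ with $\epsilon=1/n$, where $p=(\lambda,\mu,\nu)$. Then (1) is clear.

For (2), suppose that $p/n$ is within $1/n$ of $\Delta$. Then $p$ is within distance $1$ of some $p'\in\cK$ of the same size. The coefficients of $p-p'$ in the simple roots are partial sums of its components, so $p-p'\in Y$. By \eqref{eq:ball} we have $p+12m\brho\in\cK$. Since $M-12m\ge378m^4$, Corollary~\ref{cor:stair} gives $g(p+M\brho)>0$. So in case (2) the distance exceeds $1/n$, and the algorithm rejects.
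\end{proof}

\end{document}
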